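\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\F{\mathbb F}\def\PP{\mathbb P}
\def\cM{\mathcal M}\def\cD{\mathcal D}\def\cZ{\mathcal Z}
\def\Dgn{\Delta_{g,n}}\def\eps{\varepsilon}\def\dbar{\bar\partial}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Tropical curves with many marked points]{Homology of moduli spaces of tropical curves with many marked points}
\author{Claude}
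\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the rational homology of the tropical moduli space $\Dgn$, or equivalently the top weight cohomology of $\cM_{g,n}$, for fixed $g$ and large $n$. It can occur in $g$ different degrees. For every even $g$ we show that $n+5g/2-3$ is the lowest degree in which it has the order of the Euler characteristic, that more than $99\%$ of it lies in this degree and the next two, and that its total dimension is less than $2.31$ times the absolute Euler characteristic. Similar upper bounds hold for odd $g$.

The main step is an analogue of the Singer conjecture for reduced Outer space relative to its boundary. Its $\ell^2$-homology vanishes in odd rank. In rank $2h$ it is concentrated in codimension $h$, where its dimension is the normalized Masur--Veech volume of the minimal stratum of abelian differentials of genus $h$.
\end{abstract}

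\maketitle
\tableofcontents

\section{Introduction}

Chan, Galatius, and Payne \cite{CGP} identified the top weight cohomology of $\cM_{g,n}$ with the reduced rational homology of the space $\Dgn$ of stable tropical curves of volume $1$. We index this homology by codimension, and put
\[
\beta_c(g,n)=\dim \widetilde H_{3g-4+n-c}(\Dgn;\Q)=\dim \Gr^W_{6g-6+2n}H^{3g-3+n+c}(\cM_{g,n};\Q).
\]
In genus $0$ and $1$, and for $n\geq 4$, the space $\Dgn$ is a wedge of $(n-2)!$ and $(n-1)!/2$ spheres of top dimension, respectively \cite{Vog,CGP}. For $g\ge2$ it is known that $\beta_c(g,n)$ vanishes unless $0\le c\le g-1$ \cite{CGP}, and that
\begin{equation}\label{eq:euler}
\sum_c(-1)^c\beta_c(g,n)=\frac{B_g}{g!}\,(n+g-2)!
\end{equation}
for large $n$, where $B_g$ is the Bernoulli number \cite{CFGP}. Individual Betti numbers have been calculated for small $g$ and $n$ \cite{CGP,BCGY,GH}. Formula \eqref{eq:euler} forces a great deal of homology when $g$ is even. It does not say in which degrees that homology lies, or how much more cancels in the alternating sum. This article addresses both questions.

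\medskip

{\bf Many marked points.} Put
\[
N_{g,n}=\frac{2\zeta(g)}{(2\pi)^g}\,(n+g-2)!.
\]
For even $g$ this is the absolute value of \eqref{eq:euler}.

\begin{theorem}\label{thm:main}
Fix $g\ge2$ and let $n\to\infty$.
\begin{enumerate}
\item If $c\ge g/2$, then $\beta_c(g,n)/N_{g,n}\to0$.
\item If $c<g/2$ and $a=g-1-2c$, then
\[
\limsup \frac{\beta_c(g,n)}{N_{g,n}}\le\frac{(\pi/2)^a}{a!}.
\]
\item If $g$ is even and $n$ is large enough, then
\[
0.92<\frac{\beta_{g/2-1}(g,n)}{N_{g,n}}<1.58
\qquad\text{and}\qquad
1\le\sum_c\frac{\beta_c(g,n)}{N_{g,n}}<2.31.
\]
\end{enumerate}
\end{theorem}

\noindent The constants do not depend on $g$. Thus the homology gathers in the middle of its possible range, in a window that does not widen with the genus.

\begin{corollary}\label{cor:mgn}
Let $g\geq 2$ be even and $n$ large enough. More than $99\%$ of the top weight cohomology of $\cM_{g,n}$ lies in the three degrees $n+7g/2-j$, for $j=4,5,6$, and more than a third of it lies in degree $n+7g/2-4$.
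\end{corollary}

{\bf Outer space and translation surfaces.} We deduce Theorem~\ref{thm:main} from results on Culler--Vogtmann Outer space. Let $C(g)$ be the chain complex of its simplicial closure, relative to the boundary. The coinvariants of $C(g)$ under $\Out(F_g)$ form Kontsevich's commutative graph complex. Let $C^{\rm red}(g)$ be the subcomplex spanned by graphs without bridges, which corresponds to reduced Outer space. We write $b^{(2)}_{[c]}$ for the $\ell^2$-Betti number in codimension $c$.

Let $\mathcal H(2h-2)$ be the stratum of abelian differentials of genus $h$ with a single zero. Its Masur--Veech volume is $4h$ times the measure of the set of differentials of area at most $1$, where the integer lattice in period coordinates has covolume $1$. For example, $\Vol\mathcal H(0)=\pi^2/3$ and $\Vol\mathcal H(2)=\pi^4/120$.

\begin{theorem}\label{thm:singer}
Let $g\ge2$. Then $b^{(2)}_{[c]}(C^{\rm red}(g))=0$ unless $g=2c$, and
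\[
b^{(2)}_{[h]}(C^{\rm red}(2h))=\frac{(2h-1)!}{2\,(2\pi)^{2h}}\,\Vol\mathcal H(2h-2).
\]
\end{theorem}

\noindent The first values are $1/24$, $1/640$, and $305/580608$; see \cite{Sau} for a generating function for these volumes. In particular they are, up to sign, orbifold Euler characteristics of bridgeless graphs. For $g=2$, the theta graph and the rose contribute $\frac1{12}-\frac18=-\frac1{24}$.

A twisted version of Theorem~\ref{thm:singer} lets us put the bridges back. Define the Euler numbers by $1/\cosh x=\sum E_mx^m/m!$.

\begin{theorem}\label{thm:outer}
Let $g\geq2$. Then $b^{(2)}_{[c]}(C(g))=0$ for $c\ge g/2$, and for $c<g/2$ we have
\[
b^{(2)}_{[c]}(C(g))\le\frac{(g-2)!\;|E_{2c}|}{2^g(2^g-1)\,(2c)!\,(g-1-2c)!}.
\]
\end{theorem}

Let us sketch why $g/2$ appears. We give the graph complex coefficients in the polynomials of degree $k$ on the space of complex flows on a graph, and resolve these coefficients by the Dolbeault complex of a projective space. A flow on a trivalent graph attaches a plane triangle to each vertex, and the triangles glue to a translation surface. We use its area as a Hermitian metric on $\mathcal O(k)$. As $k\to\infty$, all graphs cancel in pairs except those dual to Delaunay triangulations. For these, the area is a Hermitian form with equally many positive and negative eigenvalues. Holomorphic Morse theory then places the homology in codimension $g/2$.

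\medskip

{\bf Related work.} Theorem~\ref{thm:singer} is analogous to the concentration of the $\ell^2$-cohomology of Teichm\"uller space in its middle degree \cite{McM}, although Outer space is not a manifold. The signature of the area form was used by Mondello \cite{Mon} to bound the Dolbeault cohomology of strata, and its curvature was related to volumes by Sauvaget \cite{Sau}. Our cancellation argument is in the spirit of the collapses in \cite{CGP} and of the Morse theory of enclosing discs in \cite{BE}. The description of marked graph homology by local systems on Outer space comes from \cite{TW,GH,BCGY}. The $p$-adic method of \S\ref{sec:approx} goes back to Harris \cite{Har} and was applied to algebraic representations by Fu \cite{Fu}. For a single representation, Corollary~\ref{cor:twist} is a form of a theorem of Boschheidgen and Jaikin-Zapirain \cite{BJ}.

\section{Outer space, flows, and $\ell^2$-Betti numbers}

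In this section we fix notation and recall the facts that we need.

\subsection{Graphs} Fix $g\ge2$. An \emph{$F_g$-graph} is a connected graph with all valences at least $3$, together with an outer isomorphism of its fundamental group with $F_g$. These index the open simplices of Outer space. The codimension of $G$ is $c(G)=\sum_v(\operatorname{val}(v)-3)$. The \emph{faces} of $G$ are the graphs $G/F$, with $F$ a forest. An \emph{expansion} of $G$ is a trivalent $F_g$-graph having $G$ as a face.

The complex $C(g)$ is spanned over $\Q$ by the $F_g$-graphs, oriented by orderings of their edges. Its differential $\partial$ is the signed sum of contractions of non-loop edges. The group $\Out(F_g)$ acts with finite stabilizers and finitely many orbits. We write $H_j$ for homology in dimension $j$, and $H_{[c]}$ for homology in codimension $c$.

\subsection{Flows} Let $\chi\colon F_g\to\{\pm1\}$ be a homomorphism, with stabilizer $\Out_\chi\subset\Out(F_g)$. Put $V=H_1(F_g;\C_\chi)$ and $d=\dim V$. Thus $d=g$ if $\chi$ is trivial, and $d=g-1$ otherwise. Inner automorphisms act on $V$ by $\pm1$. So a subgroup of finite index in $\Out_\chi$ acts linearly on $V$, by integer matrices congruent to $1$ modulo $3$.

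On an $F_g$-graph $G$, represent $\chi$ by signs $\chi_e$ on the edges. An element $p\in V$ is then a \emph{flow}: it assigns a complex number $p_h$ to each half-edge, these sum to zero at each vertex, and $p_{h'}=-\chi_ep_h$ when $e=\{h,h'\}$. We write $p_e$ for the linear form $p_h$, defined up to sign. The edge $e$ is \emph{live} if this form is nonzero, and \emph{dead} otherwise. Contracting one edge does not change the forms on the others. Hence the \emph{live graphs}, those with no dead edges, span a subcomplex $C(g,\chi)\subset C(g)$ preserved by $\Out_\chi$. For trivial $\chi$ it is $C^{\rm red}(g)$.

\subsection{$\ell^2$-Betti numbers} A \emph{finite complex} over a group $\Gamma$ is a bounded complex of finitely generated projective $\Q\Gamma$-modules. All our groups are residually finite, since $\Aut(F_g)$ and $\Out(F_g)$ are. The following form of L\"uck's theorem \cite{Luck,Far} may be taken as the definition of $b_j^{(2)}(C)$. \emph{For each $\delta>0$ there is a finite set $S\subset\Gamma\smallsetminus\{1\}$ such that
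\begin{equation}\label{eq:luck}
\left|\frac{\dim H_j(C\otimes_{\Gamma'}\Q)}{[\Gamma:\Gamma']}-b_j^{(2)}(C)\right|<\delta
\end{equation}
for every subgroup $\Gamma'$ of finite index that meets no conjugate of $S$.}

These numbers are multiplied by the index on passing to a subgroup of finite index. They are unchanged by induction, subadditive for filtrations, and satisfy the K\"unneth formula. Their alternating sum is the orbifold Euler characteristic \cite{Luck}.

\section{Approximation by finite-dimensional representations}\label{sec:approx}

Here we compare $\ell^2$-Betti numbers with homology in large representations. We will use symmetric powers to compute the former, and tensor powers to return to $\Dgn$.

Let $P\subset\GL_N(\Z_3)$ be a closed subgroup, and let $P_i$ be the kernel of its reduction modulo $3^i$. The Iwasawa algebra $\Z_3[[P_1]]$ is a Noetherian domain. A sequence of continuous finite-dimensional $\Q_3$-representations $U_r$ of $P$ is \emph{generic} if
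\[
\dim\ker(a|U_r)=o(\dim U_r)\quad\text{for all nonzero }a\in\Z_3[[P_1]].
\]

\begin{lemma}\label{lem:rank}
Suppose $P$ has no nontrivial finite normal subgroup. Let $\Gamma\to P$ be a homomorphism and $C$ a finite complex over $\Gamma$. Then $\dim H_j(C\otimes_\Gamma U_r)/\dim U_r$ converges to the same limit for all generic sequences.
\end{lemma}

\begin{proof}
The hypothesis implies that $\F_3[[P]]$ is prime \cite{AB}, and hence so is $\Z_3[[P]]$. Its Ore localization at the nonzero elements of $\Z_3[[P_1]]$ is therefore simple Artinian. An ultralimit of the normalized ranks on $U_r$ is a Sylvester matrix rank function which gives rank $1$ to these elements, so it extends to the localization. A simple Artinian ring has only one such function; see \cite[\S5]{Jai} for these two facts. Finally, the normalized Betti numbers are fixed linear combinations of the ranks of the differentials and of the idempotents defining $C$.
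\end{proof}

Let $W=\Q_3^N$. Call a representation \emph{small} if it has a $P_1$-stable lattice on which $P_1$ acts trivially modulo $3$. Subquotients of tensor powers of $W$ are small.

\begin{lemma}\label{lem:generic}
Let $U_r$ be any sequence of nonzero small representations.
\begin{enumerate}
\item The sequence $\Q_3[P/P_r]\otimes U_r$ is generic.
\item If $P_1\subset\mathrm{SL}_N$, the sequence $W^{\otimes r}\otimes U_r$ is generic.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $a$ is nonzero modulo $3$. Let $K_i$ be the congruence subgroups of $\GL_N(\Z_3)$, and put $m=N^2$. Filtered by powers of the augmentation ideal, $\F_3[[K_1]]$ has as associated graded a polynomial ring in $m$ variables. That of $\F_3[K_1/K_{i+1}]$ is the quotient by the $3^i$-th powers of the variables. Looking at the leading monomial of $a$ gives
\begin{equation}\label{eq:harris}
\dim\ker\big(a\,|\,\F_3[K_1/K_{i+1}]\big)=O(3^{i(m-1)}).
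\end{equation}
As $P_1$-modules, $\F_3[K_1/K_r]$ and $\F_3[P/P_r]$ are both multiples of $\F_3[P_1/P_r]$. Reduction modulo $3$ can only enlarge a kernel, and makes $U_r$ trivial. This proves (1).

For (2), consider the lattice of integer-valued polynomials of degree at most $D$ in the entries of $X$, as functions on $K_1=\{1+3X\}$. It is stable under translation. It has a basis of products of binomial coefficients, so its reduction modulo $3$ embeds in the functions on $K_1/K_{i+1}$ when $3^i>D$. Rationally, it contains each Schur module $W_\lambda$ with $|\lambda|\le D$ exactly $\dim W_\lambda$ times. Put $\kappa_\lambda=\dim\ker(a|W_\lambda\otimes U_r)/\dim U_r$. Then \eqref{eq:harris} gives $\sum_{|\lambda|\le D}\kappa_\lambda\dim W_\lambda=O(D^{m-1})$, uniformly in $r$. The summand is unchanged when $(1,\dots,1)$ is added to $\lambda$. Taking $D=2NR$, we get
\[
\sum_{|\lambda|=r,\ \lambda_1-\lambda_N\le R}\kappa_\lambda\dim W_\lambda=O(R^{m-2}).
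\]
By the Frobenius formula, the multiplicity of $W_\lambda$ in $W^{\otimes r}$ is
\[
O\big(N^r\,r^{-N(N-1)/2}\,\pi_\lambda\dim W_\lambda\big),
\]
where $\pi_\lambda=O(r^{-(N-1)/2})$ is the uniform multinomial probability of $(\lambda_i+N-i)_i$. So the partitions with $\lambda_1-\lambda_N\le t\sqrt r$ contribute $O(t^{m-2}r^{-1/2})$ to the normalized dimension of the kernel. The others occupy a fraction of $W^{\otimes r}$ that tends to $0$ as $t\to\infty$, uniformly in $r$. Indeed $\dim W_\lambda=O((\lambda_1-\lambda_N)^{N(N-1)/2})$ for these, and the multinomial distribution, centered and divided by $\sqrt r$, has bounded moments.
\end{proof}

\begin{corollary}\label{cor:twist}
Let $C$ be a finite complex over $\Gamma$, let $\Gamma\to\GL_N(\Z)$ be a homomorphism, and let $\delta>0$. There is a subgroup $\Gamma'$ of finite index such that
\[
\left|\frac{\dim H_j(C\otimes_{\Gamma'}U)}{[\Gamma:\Gamma']\dim U}-b^{(2)}_j(C)\right|<2\delta
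\]
for all $j$ and all nonzero subquotients $U$ of tensor powers of $\Q^N$.
\end{corollary}

\begin{proof}
Choose a normal subgroup $\Gamma_0$ of finite index that acts trivially modulo $3$ and avoids the set $S$ in \eqref{eq:luck}. The closure $P$ of its image is torsion-free. Let $\Gamma'\subset\Gamma_0$ be the preimage of $P_r$. By Lemmas~\ref{lem:rank} and~\ref{lem:generic}(1), the normalized Betti numbers for $U$ and for $\Q$ have the same limit as $r\to\infty$. The convergence is uniform in $U$, because $U$ may vary with $r$.
\end{proof}

\begin{lemma}\label{lem:ext}
Let $1\to K\to E\to\Gamma\to1$ be an extension of residually finite groups, where $K$ has a finite classifying space. Let $C$ and $C'$ be finite complexes over $\Gamma$ and $E$, with an $E$-equivariant quasi-isomorphism $C'\to C$. Then
\[
b^{(2)}_m(C')\le\sum_{i+j=m}b_i^{(2)}(C)\,b_j^{(2)}(K).
\]
\end{lemma}

\begin{proof}
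Choose a normal subgroup $E_0$ of finite index that avoids the sets $S$ for $C'$ and for $K$. Let $K_0=K\cap E_0$. Apply Corollary~\ref{cor:twist} to the action of $E_0/K_0$ on $H_*(K_0;\Z)$ modulo torsion, and let $E'\subset E_0$ be the preimage of the resulting subgroup $\Gamma'$. There is a spectral sequence
\[
H_i\big(C\otimes_{\Gamma'}H_j(K_0;\Q)\big)\Longrightarrow H_{i+j}(C'\otimes_{E'}\Q).
\]
Divide the dimensions by $[E:E']=[K:K_0][\Gamma:\Gamma']$ and let $\delta\to0$.
\end{proof}

\section{A Morse inequality}\label{sec:morse}

In this section we extend Demailly's holomorphic Morse inequality to graph complexes. Fix $\chi$, and a torsion-free subgroup $\Gamma\subset\Out_\chi$ of finite index that acts linearly on $V$. \emph{Until the end of \S\ref{sec:singer}, all graphs and expansions are live.}

``Definable'' will mean definable in the real field with the exponential function, which is o-minimal \cite{Wil}. We need two consequences \cite{vdD}. The boundary of a definable set has measure zero. In a definable family of maps, the number of isolated points in a fiber is bounded.

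\begin{definition}
A \emph{weight} is a $\Gamma$-equivariant collection of smooth definable functions $\Phi_G\colon V\smallsetminus\{0\}\to\R_{>0}$ with $\Phi_G(tp)=|t|^2\Phi_G(p)$ and $\Phi_{G/e}\ge\Phi_G$. The contraction $G\to G/e$ is \emph{level} at $p$ if $\Phi_{G/e}(p)=\Phi_G(p)$. The level contractions generate an equivalence relation, whose classes are the \emph{level classes} at $p$. We require each level class to consist of faces of a single graph.
\end{definition}

The level terms of $\partial$ define a differential $\partial_0$ on the span of each level class. Let $B_G\subset\PP V$ be the set of points at which the class of $G$ is not acyclic. Let $\theta_G=\frac i{2\pi}\partial\dbar\log\Phi_G$ be the curvature form of the metric that $\Phi_G$ defines on $\mathcal O(1)$. Let $B_G(q)\subset B_G$ be the subset on which $\theta_G$ is nondegenerate with $q$ negative eigenvalues.

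\begin{proposition}\label{prop:morse}
With sums taken over $\Gamma$-orbits of graphs,
\begin{align}
\limsup_{k\to\infty}\frac{\dim H_{[j]}(C(g,\chi)\otimes_\Gamma\Sym^kV^*)}{\dim\Sym^kV^*}&\le\sum_G\int_{B_G(j-c(G))}|\theta_G^{d-1}|,\label{eq:morse}\\
\sum_G(-1)^{c(G)}&=\sum_G(-1)^{c(G)}\int_{B_G}\theta_G^{d-1}.\label{eq:index}
\end{align}
\end{proposition}

We will use Demailly's estimate \cite{Dem}, \cite[\S3.2]{MM}, in the following form. Let $L$ be a Hermitian holomorphic line bundle with curvature form $\theta$ on a compact complex manifold of dimension $m$, and let $O$ be an open set with smooth boundary. Let $N_k(\lambda)$ be the largest dimension of a space of $L^k$-valued $(0,q)$-forms supported in $O$ on which $\|\dbar u\|^2+\|\dbar^*u\|^2\le\lambda k\|u\|^2$. Then
\begin{equation}\label{eq:demailly}
\lim_{\lambda\to0}\limsup_{k\to\infty}\frac{m!\,N_k(\lambda)}{k^m}\le\int_{O(q)}|\theta^m|.
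\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:morse}]
Outside a null set, level classes are locally constant, and the forms $\theta_G$ agree on each class. An acyclic class has Euler characteristic zero. Since each $\theta_G^{d-1}$ has total integral $1$, this proves \eqref{eq:index}.

Let $Y$ be the disjoint union of one copy of $\PP V$ for each orbit of graphs, with a fixed Hermitian metric. Give $\mathcal O(k)$ the metric $|f|^2\Phi_G^{-k}$ on the copy for $G$, and give its $(0,q)$-forms total degree $c(G)+q$. Then $\partial$ acts on these forms through holomorphic identifications between the copies, and with the usual signs it anticommutes with $\dbar$. Its norm is bounded independently of $k$, because $\Phi_{G/e}\ge\Phi_G$. For $t>0$ put
\[
D=k^{-1/2}\dbar+t\partial.
\]
Since $\mathcal O(k)$ has no higher cohomology, $D$ computes the homology in \eqref{eq:morse}. It is a bounded perturbation of an elliptic complex, so this homology is represented by the smooth forms $u$ of total degree $j$ with $Du=D^*u=0$. Such a form satisfies
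\begin{equation}\label{eq:energy}
\|\dbar u\|+\|\dbar^*u\|=O(t\sqrt k)\,\|u\|.
\end{equation}

On each acyclic level class take the canonical contracting homotopy $\partial_0^*(\partial_0\partial_0^*+\partial_0^*\partial_0)^{-1}$, with adjoints formed in the basis of graphs. On the other classes take $0$. This defines an operator $s$, with $\partial_0s+s\partial_0=1$ outside $B=\bigsqcup B_G$. It is a finite sum of weight-preserving identifications, whose coefficients are locally constant outside a closed null set. Multiply these coefficients by a cutoff function that vanishes near that set. The result is an operator $s'$ with smooth coefficients. Both $s'$ and its graded commutator with $\dbar$ are bounded independently of $k$.

Put $R=1-\partial s'-s'\partial$. Away from $\overline B$, the cutoff region, the boundaries of the level loci, and finitely many translates of the last two, $R$ equals $-(\partial-\partial_0)s-s(\partial-\partial_0)$. Every term of this operator increases the weight strictly, and hence uniformly on compact sets. So we can choose an open set $O\supset\overline B$, with $O\smallsetminus B$ of arbitrarily small measure, and a cutoff function $\zeta$ supported in $O$, such that $\|(1-\zeta)R\|\to0$ as $k\to\infty$.

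For $u$ as above, $\langle(Ds'+s'D)u,u\rangle=0$. Hence $\langle(\partial s'+s'\partial)u,u\rangle=O(t^{-1}k^{-1/2})\|u\|^2$. For large $k$ it follows that
\[
\tfrac12\|u\|^2\le|\langle\zeta Ru,u\rangle|\le\|R\|\,\|u\|\,\|\zeta u\|.
\]
The norm of $R$ is bounded independently of $k$ and $t$. So $u\mapsto\zeta u$ is injective, and by \eqref{eq:energy} its image is a space of the kind counted by $N_k(\lambda)$, with $\lambda=O(t^2)$. Apply \eqref{eq:demailly} on each component of $Y$, let $t\to0$, and then shrink $O$.
\end{proof}

\section{Weights from triangles}

We now construct weights for which the sets $B_G$ lie near the Delaunay triangulations, and estimate their curvature.

\subsection{The weights} Let $T$ be trivalent and let $p\in V$. The three numbers $p_h$ at a vertex $v$ are the sides of a plane triangle, possibly degenerate. Let $A_v$ be its area, $\rho_v$ the radius of the smallest disc containing it, and $\psi_v$ the product of its side lengths. For $0<\eps\leq1$ put
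\[
A_T=\sum_vA_v,\qquad N_T=\Big(\max_v\rho_v^3+\sum_v\psi_v\Big)^{1/3},\qquad W_T=A_T+\eps N_T^2.
\]
Here $\max_v\rho_v$ is a norm on $V$, and $N_T$ is comparable to $\|p\|=(\sum_e|p_e|^2)^{1/2}$.

For $0<\eta<1/2$ we smooth $W_T$ as follows. Replace $A_v$ by $(A_v^2+\eta\|p\|^4)^{1/2}$, and each length $|p_e|$ in $\psi_v$ by $(|p_e|^2+\eta\|p\|^2)^{1/2}$. Replace $\max\rho_v$ by the smooth norm
\[
\Big(\sum_v\min_{z\in\C}\sum_{i=1}^3\big(|z_{v,i}-z|^2+\eta\|p\|^2\big)^{1/\eta}\Big)^{\eta/2},
\]
where the $z_{v,i}$ are the corners of the triangle at $v$. The resulting function $W_T^\eta$ has gradient $O(\|p\|)$, and tends to $W_T$ locally uniformly as $\eta\to0$.

Let $\sigma(x)=\exp(1-\eta/(x-1+\eta))$ for $x>1-\eta$, and $\sigma(x)=0$ otherwise. Define $\Phi_G$ by
\begin{equation}\label{eq:phi}
\sum_{T\text{ an expansion of }G}\sigma(W^\eta_T/\Phi_G)=1.
\end{equation}
The sum is not empty, since among three or more nonzero linear forms some two have nonzero sum. We call $T$ \emph{active} for $G$ at $p$ if its term is nonzero. The function $\Phi_G$ is smooth, and lies between $\max W_T^\eta$ and $(1-\eta)^{-1}\max W_T^\eta$. Its differential is a positive combination of the $dW_T^\eta$ for active $T$, with coefficients of sum $1+O(\eta)$.

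A contraction is level exactly when it does not change the set of active expansions. So the $\Phi_G$ form a weight. They also form a definable family in $(\eps,\eta)$.

\subsection{Cancellation} Suppose that $p$ is nonzero on every edge of $T$. Each edge is a side of two triangles; let $\alpha,\beta\in[0,\pi]$ be the two angles opposite to it. We call the edge \emph{long} if $\alpha+\beta\ge\pi$, and \emph{strictly long} if $\alpha+\beta>\pi$. We call $T$ \emph{Delaunay} at $p$ if no edge is strictly long.

\begin{lemma}\label{lem:flip}
If a non-loop edge $e$ is not long, then $T/e$ has an expansion $T'$ with $W_{T'}(p)>W_T(p)$.
\end{lemma}

\begin{proof}
The three ways to split the $4$-valent vertex of $T/e$ are the three pairings of its flows $a,b,c,d$. Put $m_1=|ab|+|cd|$, $m_2=|ac|+|bd|$, and $m_3=|ad|+|bc|$. The pairing $ab|cd$ contributes $\psi=|a+b|\,m_1$ to $\sum\psi_v$. The law of cosines in its two triangles gives
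\[
\psi^2=m_1m_2m_3-2m_1|abcd|(\cos\alpha+\cos\beta).
\]
So a pairing is long exactly when $\psi^2\ge m_1m_2m_3$, and then its new edge has nonzero flow. Order the four vectors by argument to form a convex quadrilateral $\Pi$. Its angles sum to $2\pi$, so one of its diagonals $f$ is long. Let $T'$ be the corresponding expansion. It has strictly larger $\sum\psi_v$ than $T$.

It remains to see that $f$ maximizes the area and $\max\rho_v$ among the three pairings. First, the two triangles of any pairing have congruent copies in $\Pi$ with disjoint interiors. This is clear for the diagonals. For the third pairing we may assume, by continuity, that $\Pi$ is strictly convex. Label its sides $a,b,c,d$ in order, starting from the corner $0$, so that $b\wedge c$ is the least of the four determinants of consecutive sides. Then $a\wedge c=c\wedge d-b\wedge c\ge0$ and $b\wedge d=a\wedge b-b\wedge c\ge0$. So $a+c$ lies in $\Pi$, and cuts it into a parallelogram and the two required triangles.

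Second, the smallest disc containing one of the triangles of $f$ contains $\Pi$. If both angles opposite $f$ are at least $\pi/2$, this is the disc with diameter $f$. Otherwise take the triangle whose angle opposite $f$ is acute. Its smallest enclosing disc contains the part of its circumdisc beyond $f$. That part contains the other triangle, because $f$ is long.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $F\subset T$ be a forest of long edges, and let $e$ be strictly long. Then $F\cup e$ is a forest. Let $T'$ be an expansion of $T/(F\cup e)$ whose new edges have nonzero flow and are long. Then $T'$ is an expansion of $T/(F\smallsetminus e)$.
\end{lemma}

\begin{proof}
Along a cycle of length $m$, the angles opposite the edges sum to at most $m\pi$, since each triangle contributes two of its angles. So no cycle of long edges contains $e$.

Consider any tree of long edges. Trivialize $\chi$ on it, draw its triangles counterclockwise, and glue them to form a closed polygon $\Pi$. Let $f$ be an edge of the tree, with opposite angle $\alpha$ on one side. We claim that the part of $\Pi$ on that side has angles at most $\pi-\alpha$ at the ends of $f$, and lies in the circular cap of points that see $f$ under an angle at least $\alpha$. This follows by induction on the number of triangles. If $f'$ is another side of the first triangle, with opposite angle $\alpha'$, then the angle opposite $f'$ in the next triangle is at least $\pi-\alpha'$. So everything beyond $f'$ lies in the cap for $f$, and adds at most $\alpha'$ to the angle between $f$ and $f'$.

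Thus the angle of $\Pi$ at an end of $f$ is at most $2\pi-\alpha-\beta\le\pi$. It follows that $\Pi$ is convex, in the sense that its sides occur in the cyclic order of their arguments.

Now let $\Pi$ come from the component of $F\cup e$ containing $e$, and let $\Pi'$ be the corresponding polygon for $T'$. They differ only by permuting sides with equal arguments. The angles of $\Pi$ at the ends of $e$ are less than $\pi$, so $e$ is also a diagonal of $\Pi'$. If it is not an edge of $T'$, it is crossed by a long edge $e'$ of $T'$. Consider the quadrilateral with diagonals $e$ and $e'$. By the claim, its angles at the ends of $e'$ sum to more than $\pi$, and its angles at the ends of $e$ sum to at least $\pi$. This is impossible.
\end{proof}

Let $\cZ_G\subset\PP V$ be the union of the hyperplanes $p_e=0$, over all edges $e$ of the finitely many trivalent graphs that share a face with an expansion of $G$. Let $\cD_G\subset\PP V$ be the set of $p$ for which $G=T/F$, with $p$ nonzero on the edges of $T$, with $T$ Delaunay, and with every edge of $F$ long.

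\begin{proposition}\label{prop:cancel}
Fix $\eps$. Every neighborhood of $\cZ_G\cup\cD_G$ contains $B_G$ for all small $\eta$.
\end{proposition}

\begin{proof}
Otherwise there are $\eta_i\to0$ and points $p_i$ in the corresponding sets $B_G$, converging to some $p\notin\cZ_G\cup\cD_G$. We may assume that the level class of $G$ at $p_i$ is independent of $i$, and that one expansion $T$ is always active. If $T/F$ is in this class, then $T$ maximizes $W(p)$ among the expansions of $T/F$. By Lemma~\ref{lem:flip} the edges of $F$ are long at $p$. Since $p\notin\cD_G$, some edge $e$ of $T$ is strictly long.

Let $T/F$ be any member of the class. By Lemmas~\ref{lem:flip} and~\ref{lem:unique}, every expansion of $T/(F\cup e)$ that maximizes $W(p)$ is an expansion of $T/(F\smallsetminus e)$. For large $i$ these two graphs therefore have the same active expansions at $p_i$, and both lie in the class. So the class is a cone on $e$, and is acyclic. This is a contradiction.
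\end{proof}

\subsection{Delaunay triangulations} Let $p\in\cD_G$, with $T$ as in the definition.

No triangle of $T$ is degenerate. Otherwise take a degenerate triangle whose longest side $e$ is as long as possible. The angle opposite $e$ is $\pi$, so the other angle opposite $e$ is $0$. The triangle across $e$ is then degenerate and has a longer side.

Hence the triangles glue to a closed flat surface $X$ with holonomy $\pm1$. At each vertex of $G$ they form a strictly convex polygon inscribed in a circle. We call an expansion of $G$ \emph{planar} if it triangulates these polygons. Near $p$, all planar expansions have the same area function. It is a Hermitian form $Q$, a sum of terms $\frac12\operatorname{Im}(\overline{p_h}\,p_{h'})$. Other expansions have smaller area, because the convex order of the sides of a polygon is the only one that maximizes its signed area.

\begin{lemma}\label{lem:signature}
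If $c(G)>0$, then $\cD_G$ has measure zero. Where $Q>0$, the curvature form $\theta_Q$ of $Q$ is either degenerate or has exactly $d/2$ negative eigenvalues.
\end{lemma}

\begin{proof}
If $c(G)>0$, some quadrilateral with consecutive sides $a,b,c,d$ is inscribed in a circle, so $ac/bd$ is real. If this holds on a set of positive measure, the ratio is constant. Then the linear form $a$ is a rational multiple of $b$ or of $d$, which contradicts strict convexity.

Since $Q(\bar p)=-Q(p)$, the form $Q$ has equally many positive and negative eigenvalues. The form $\theta_Q$ is a positive multiple of the restriction of $Q$ to $p^\perp$.
\end{proof}

The next lemma is a variant of a result of Masur and Smillie \cite{MS}. Let $\lambda$ and $\ell$ be the least and greatest of the lengths $|p_e|$ on $T$.

\begin{lemma}\label{lem:cylinder}
Suppose $X$ has area at most $3$. Then $\lambda\le20$, and in each triangle the two shortest sides have product $O(1)$.

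If $\ell>40$, there are a cycle $\gamma\subset T$ on which $\chi$ is trivial, and a signed sum $w$ of flows on edges leaving $\gamma$, with $0<|w|=O(1/\ell)$ and the following property. Each polygon of $G$ met by $\gamma$ has its corners on two opposite arcs of its circle, each with chord $w$. The edges of $\gamma$ are the edges joining these two arcs, and have length $\ell-O(1)$.
\end{lemma}

\begin{proof}
The open circumdisc of a Delaunay triangle immerses isometrically in $X$ and avoids the vertices \cite{MS,BS}. Suppose a triangle has a side longer than $20$, so that its circumradius $r$ exceeds $10$. The concentric unit disc has area greater than $3$, so two of its points are identified. The identification is by a translation, since a half-turn would fix a point of the disc. So the center lies in an embedded flat cylinder, with circumference vector $w$ of length less than $2$. The cylinder contains the image of the strip of half-width $(r^2-|w|^2/4)^{1/2}$ parallel to $w$. Comparing areas gives $|w|\le3/r$. Vertices of $X$ on the circle lie outside this strip, and hence on two arcs with chord $w$. So the triangle has one side of length at most $|w|$, and two sides that cross the cylinder. This proves the first assertions.

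If $\ell>40$, take the cylinder crossed by the longest edge, and let $\gamma$ consist of the edges met by its core curve. Each of them crosses the cylinder once and has its midpoint deep inside. The cylinder constructed from either adjacent triangle has a closed geodesic of length less than $1$ through this midpoint, so it is the same cylinder. The short sides along either boundary sum to $\pm w$.
\end{proof}

\subsection{Curvature estimates} The curvature of $\Phi_G$ is unbounded as $\eta\to0$. The following lemma controls its integral by first derivatives alone.

\begin{lemma}\label{lem:jac}
Let $f$ range over a definable family of smooth functions on open subsets of $\R^m$. Let $I,J$ be sets of indices of equal size. For every measurable set $O$,
\[
\int_O\big|\det(\partial_i\partial_jf)_{i\in I,j\in J}\big|\le C\prod_{i\in I}\sup_O|\partial_if|\prod_{j\notin J}\sup_O|x_j|,
\]
where $C$ depends only on the family.
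\end{lemma}

\begin{proof}
The integrand is the absolute Jacobian of the map $((\partial_if)_{i\in I},(x_j)_{j\notin J})$. Each point has a bounded number of regular preimages. Apply the area formula.
\end{proof}

Let $\cD_G^\delta\subset\cD_G$ be the compact subset on which $T$ can be chosen with $\lambda/\ell\ge\delta$.

\begin{lemma}\label{lem:thick}
Each point of $\cD_G^\delta$ has a neighborhood on which $\theta_G\to\theta_Q$ and $\theta_G^{d-1}\to\theta_Q^{d-1}$ in $L^1$, as $\eps,\eta\to0$.
\end{lemma}

\begin{proof}
On a fixed neighborhood, only planar expansions are active when $\eps$ and $\eta$ are small. So $\log(\Phi_G/Q)\to0$ in $C^1$. By Lemma~\ref{lem:jac}, every minor of its Hessian tends to $0$ in $L^1$.
\end{proof}

\begin{proposition}\label{prop:thin}
For each $\eps$ and $\delta$, there is a neighborhood $O$ of $\cZ_G\cup(\cD_G\smallsetminus\cD_G^\delta)$ such that
\[
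\limsup_{\eta\to0}\int_O|\theta_G^{d-1}|=O(\delta^{1/3}).
\]
The implied constant is independent of $\eps$.
\end{proposition}

\begin{proof}
Write $\Phi=\Phi_G$. Up to a constant, the integral over a subset of $\PP V$ equals the integral of $|(\partial\dbar\Phi)^d|$ over the part of its cone where $1\le\Phi\le2$. We call this the mass. In any holomorphic coordinates $z_j=x_j+iy_j$, the density is bounded by a sum of absolute minors of the real Hessian. In each of these minors, $I$ and $J$ both contain exactly one of $x_j,y_j$ for every $j$.

For fixed $\eps$, both $p$ and $d\Phi$ are bounded in this region. By Lemma~\ref{lem:jac}, a small neighborhood of $\cZ_G$ has mass less than $\delta$, uniformly in $\eta$. Remove this neighborhood. What remains to be covered is a compact set of flows $p$ representing points of $\cD_G$, with $\lambda/\ell\le\delta$ and $\frac12\le\max_{T'}W_{T'}(p)\le3$. For these, Lemma~\ref{lem:cylinder} applies, $\ell$ is bounded below, and $\eps\ell^2=O(1)$. By Lemma~\ref{lem:flip} and the convexity shown in Lemma~\ref{lem:unique}, the expansions that maximize $W(p)$ are planar. So only planar expansions are active near $p$ for small $\eta$. All bounds below hold on a neighborhood of $p$, for small $\eta$.

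The \emph{type} of $p$ consists of $T$, the ordering of its edges by length, the dyadic interval containing each length, and, when $\ell>40$, the cycle $\gamma$ and the linear form $w$. We claim that the neighborhoods of the points of one type have total mass $O((\lambda/\ell)^{1/2})$.

\emph{Step 1: the bound $O(\lambda\ell)$.} Choose a basis $z_1,\dots,z_d$ of $V^*$ among the edges of $T$, greedily by increasing length. Each edge is then a combination of basis edges that are no longer than itself. Call a tangent vector $\dot p$ \emph{tame} if $\dot p_e=O(|p_e|)$ for all edges of $T$. The real and imaginary directions of each $z_j\partial/\partial z_j$ are tame. Writing each area in terms of the two shortest sides shows that $dQ(\dot p)=O(1)$ for tame $\dot p$. The terms $\eps N^2$ contribute $O(\eps\ell^2)$. So $d\Phi(\dot p)=O(1)$, and each index $j$ contributes a bounded factor in Lemma~\ref{lem:jac}. Since $|z_1|=\lambda$ and $d\Phi=O(\ell)$, the first index contributes $O(\lambda\ell)$.

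\emph{Step 2: the bound $O(\ell^{-2})$.} We may assume $\ell>40$. Consecutive edges of $\gamma$ differ by short edges, and $\gamma$ itself supports a flow. So the basis contains exactly one edge $u$ of $\gamma$, and $\partial/\partial u$ is that flow. Replace the coordinate $u$ by $\tau=u/w=x+iy$. By Lemma~\ref{lem:cylinder}, $x=O(1)$ and $|\tau|$ is comparable to $\ell/|w|$, so $|\tau|^{-1}=O(\ell^{-2})$. The form $w$ is a combination of basis edges of length at most $|w|$. Hence $\tau\partial/\partial\tau$ and the remaining $z_j\partial/\partial z_j$ are tame in the new coordinates. In particular $\Phi_y=O(|\tau|^{-1})$.

Changing $x$ by $s$ twists the cylinder. In each polygon met by $\gamma$, it translates the corners on one arc by $sw$. This preserves $Q$, because the short sides along either boundary sum to $\pm w$. Let $T'$ be planar. For $|s|\le2$, the sides of its triangles that join the two arcs change in length by $O(|w|^2/\ell)$, and the other sides do not change. The diameter of the smallest disc containing a triangle that meets both arcs exceeds its longest side by $O(|w|^2/\ell)$. So $\max\rho_v$ changes by $O(|w|^2/\ell)$. Its smoothing is convex in $s$, and therefore has derivative $O(|w|^2/\ell)$. The derivative of $\sum\psi_v$ is $O(|w|^3)$. It follows that
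\[
\Phi_x=O(\eps|w|^2)=O(|\tau|^{-2}).
\]

Now consider a minor. If $x\in I$, the coordinate $\tau$ contributes at most $\sup|\Phi_x|\sup|\tau|=O(|\tau|^{-1})$ in Lemma~\ref{lem:jac}. If $x\in J$, we transpose the minor and get the same bound. Otherwise it contributes $\sup|\Phi_y|\sup|x|=O(|\tau|^{-1})$. The other coordinates contribute bounded factors. This proves the bound $O(\ell^{-2})$.

The geometric mean of the two bounds proves the claim. Finally, $\lambda$ is bounded above and $\ell$ below, so the number of types with $\lambda/\ell$ comparable to $2^{-m}$ is at most polynomial in $m$. Summing over $m$ gives $O(\delta^{1/3})$.
\end{proof}

\section{Calculations on Outer space}

In \S\ref{sec:singer} we prove Theorem~\ref{thm:singer} together with its twisted version. In \S\ref{sec:dead} we restore the dead edges and prove Theorem~\ref{thm:outer}.

\subsection{Live graphs}\label{sec:singer}

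\begin{theorem}\label{thm:live}
For every $\chi$, we have $b^{(2)}_{[j]}(C(g,\chi))=0$ unless $j=d/2$.
\end{theorem}

\begin{proof}
Let $j\ne d/2$, and let $\Gamma$ be as in \S\ref{sec:morse}. Apply \eqref{eq:morse} to the weight \eqref{eq:phi}. Let $\eta\to0$, then $\eps\to0$, then $\delta\to0$. By Propositions~\ref{prop:cancel} and~\ref{prop:thin}, up to an error $O(\delta^{1/3})$ only arbitrarily small neighborhoods of the sets $\cD_G^\delta$ contribute. By Lemmas~\ref{lem:thick} and~\ref{lem:signature}, their contribution tends to $0$. Therefore
\[
\dim H_{[j]}(C(g,\chi)\otimes_\Gamma\Sym^kV^*)=o(\dim\Sym^kV^*).
\]
This holds also for every subgroup of finite index in $\Gamma$. Now apply Corollary~\ref{cor:twist}, which is uniform in $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:singer}]
Let $\chi$ be trivial. The vanishing is Theorem~\ref{thm:live}. For $g=2h$, the remaining Betti number is the absolute orbifold Euler characteristic, which we compute by taking the same limit in \eqref{eq:index}. At almost every point of $\cD_T$ no edge is long. By Lemma~\ref{lem:flip}, the level class of $T$ there is $\{T\}$ for small $\eta$, so the point lies in $B_T$. The Euler characteristic is therefore
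\[
\sum_T\frac1{|\Aut T|}\int_{\cD_T}\theta_Q^{g-1},
\]
summed over isomorphism classes of bridgeless trivalent graphs.

Almost every translation surface with marked zeros has a unique Delaunay triangulation \cite{MS}, and flows on the dual graph are its period coordinates. The area $Q$ depends only on the absolute periods. So it is nondegenerate exactly when $X$ has a single vertex, that is, on $\mathcal H(2h-2)$. In a symplectic basis its eigenvalues are then $\pm\frac12$. The integral of $|\theta_Q^{g-1}|$ over a set is $g!\,\pi^{-g}|\det Q|$ times the measure of the part of its cone where $Q\le1$. The sum above thus has absolute value $g!\,(2\pi)^{-g}\Vol\mathcal H(2h-2)/2g$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:outer}}\label{sec:dead} Fix a \emph{nontrivial} $\chi$, so that $d=g-1$ and $\Out_\chi$ has index $2^g-1$. Let $G$ be any $F_g$-graph. A \emph{tadpole} of $G$ is a loop at a trivalent vertex on which $\chi$ is trivial.

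Consider the connected components of the union of the live edges. If they have ranks $g_i$ and flow spaces of dimensions $d_i$, then $\sum g_i\geq\sum d_i=g-1$. So there is at most one cycle in $G$ disjoint from all of them. The \emph{pieces} of $G$ are these components, together with that cycle if it exists; for the cycle, $g_i=1$ and $d_i=0$. When the remaining edges are detached from the pieces, they form a union of trees. Let $m_i$ be the number of leaves attached to the $i$-th piece.

Contracting an edge of a piece, or an interior edge of a tree, preserves this structure. Any other contraction increases the triple
\[
\textstyle\big(-\#\text{pieces},\ \ \sum_{\text{live pieces}}g_i,\ \ \sum m_i\big)
\]
in lexicographic order. Filter $C(g)$ accordingly. The associated graded is a direct sum of complexes $C_{\mathcal S}$, indexed by the free splitting $\mathcal S$ of $F_g$ obtained by collapsing the pieces and the interior edges of the trees. The number $a$ of tadpoles is the number of live pieces with $g_i=m_i=1$, so it depends only on $\mathcal S$.

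\begin{lemma}\label{lem:stratum}
The $\ell^2$-homology of $C_{\mathcal S}$, with respect to the stabilizer of $\mathcal S$, vanishes outside codimension $(g-1-a)/2$.
\end{lemma}

\begin{proof}
The graphs in $C_{\mathcal S}$ are obtained by choosing the pieces, their attaching points, and the trees independently. Indeed, for any such choice the flows on the pieces span a space of dimension $g-1$, so all other edges are dead.

A subgroup of finite index in the stabilizer of $\mathcal S$ is an extension of a subgroup of finite index in $\prod\Out(F_{g_i})$ by the group of twists \cite{Lev}
\[
K=\prod_{g_i\ge2}F_{g_i}^{\,m_i}\times\prod_{g_i=1}\Z^{m_i-1}.
\]
This group moves the attaching points around the pieces. The attaching points range over a product of universal covers of the pieces, modulo simultaneous translation on each piece of rank one. This space is contractible. So forgetting the attaching points is a quasi-isomorphism from $C_{\mathcal S}$ to a tensor product. Up to a shift, its factors are the complexes $C(g_i,\chi_i)$ for $g_i\ge2$ and complexes of trees with labeled leaves. The latter have homology only in codimension $0$ \cite{Vog}.

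If some piece has $g_i=1$ and $m_i>1$, then $K$ is $\ell^2$-acyclic. Otherwise its $\ell^2$-homology lies in degree $\sum_{g_i\geq2}m_i$, the dimension of the space of attaching points. By Lemma~\ref{lem:ext} and Theorem~\ref{thm:live}, the $\ell^2$-homology of $C_{\mathcal S}$ vanishes in the first case. In the second it lies in codimension $\sum_{g_i\ge2}d_i/2=(g-1-a)/2$.
\end{proof}

Let $X_a$ be the sum of $(-1)^{c(G)}/|\Aut G|$, over isomorphism classes of graphs $G$ of rank $g$ and nontrivial classes $\chi\in H^1(G;\pm1)$ with exactly $a$ tadpoles. By Lemma~\ref{lem:stratum}, $b^{(2)}_{[c]}(C(g))$ vanishes for $2c>g-1$, and otherwise
\begin{equation}\label{eq:bound}
(2^g-1)\,b^{(2)}_{[c]}(C(g))\le|X_{g-1-2c}|.
\end{equation}

It remains to count. By Kontsevich's formula \cite{Kon,CFGP}, the sum of $(-1)^{c(G)}/|\Aut G|$ over stable graphs of rank $r$ with $b$ labeled legs is $B_r(r+b-2)!/r!$, with the convention $\sum B_rx^r/r!=x/(1-e^{-x})$. A graph with $b$ distinguished tadpoles arises by attaching loops to the legs of a graph of rank $g-b$, and this contributes a symmetry factor $1/(2^bb!)$. By inclusion and exclusion,
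\begin{align*}
\frac{1}{(g-2)!}\sum_aX_ay^a&=[x^g]\ e^{(y-1)x/2}\sum_r(2^r-1)B_r\frac{x^r}{r!}\\
&=[x^g]\ e^{yx/2}\,\frac{x/2}{\cosh(x/2)}.
\end{align*}
Hence $X_a=(g-2)!\,E_{g-1-a}/(2^g(g-1-a)!\,a!)$. With \eqref{eq:bound}, this proves Theorem~\ref{thm:outer}. \qed

\section{Applications to $\Dgn$ and $\cM_{g,n}$}

We now express the homology of $\Dgn$ through a representation of $\Aut(F_g)$, and show that for large $n$ it is bounded by $\ell^2$-Betti numbers.

\subsection{Configurations on a graph} For a based graph $G$ of rank $g$, let $Z\subset G^n$ be the set where two coordinates agree or one is the base point. The homology of the pair $(G^n,Z)$ depends only on the based homotopy type of $G$. For a rose, $G^n\smallsetminus Z$ is a disjoint union of
\[
(g)_n=g(g+1)\cdots(g+n-1)
\]
open cells. So the homology is a representation $M_n$ of $\Aut(F_g)$, of dimension $(g)_n$, in degree $n$. It is defined over $\Z$.

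Let $C^\bullet(g)$ be the complex of $F_g$-graphs with a base point in the universal cover. It is a finite complex over $\Aut(F_g)$. Forgetting the base point is a quasi-isomorphism to $C(g)$. The only nonzero $\ell^2$-Betti number of $F_g$ is $b_1^{(2)}=g-1$, so Lemma~\ref{lem:ext} gives
\begin{equation}\label{eq:based}
b^{(2)}_{[c]}(C^\bullet(g))\le(g-1)\,b^{(2)}_{[c]}(C(g)).
\end{equation}

By \cite[\S5.2]{CGP}, the reduced homology of $\Dgn$ is computed by graphs with no vertex weights and with distinct marked points. Filter this complex by the number of edges left after forgetting all markings but the first, as in \cite{BCGY}. The first page has a single row, with coefficients $M_{n-1}$. Hence
\begin{equation}\label{eq:conf}
\beta_c(g,n)=\dim H_{[c]}\big(C^\bullet(g)\otimes_{\Aut(F_g)}M_{n-1}\big).
\end{equation}

We need the algebraic description of $M_n$; see \cite{TW,GH}. Let $L$ be the free Lie algebra on $x_1,\dots,x_n$, modulo brackets with a repeated letter. Then $M_n$ is the part of multidegree $(1,\dots,1)$ in the coordinate ring of $\operatorname{Hom}(F_g,\exp L)\cong L^g$. Indeed, the cells above are $g$-tuples of words, and pinching, folding, and reversing circles act by deconcatenation, shuffle, and antipode. The order of vanishing at $0$ filters $M_n$, and its $m$-th graded piece is a sum of copies of $H^{\otimes m}$, where $H=H_1(F_g;\Q)$. By the Magnus expansion, an automorphism acts trivially on $M_n$ exactly when it acts trivially on the free nilpotent quotient of class $n$.

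\begin{lemma}\label{lem:degenerate}
Fix $s$ and $r_0$. The representation $M_n$ has a filtration in which graded pieces of the form $M_s^{\otimes r}\otimes H^{\otimes m}$, with $r\ge r_0$, make up a fraction of the dimension that tends to $1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Split the letters into $a=\lfloor n/2\rfloor$ early ones and $b=n-a$ late ones. By Lazard elimination, the free Lie algebra is $L'\rtimes L''$. Here $L''$ is free on the late letters, and $L'$ is free on the brackets $[\cdots[x_i,x_{j_1}],\dots,x_{j_k}]$ with $i$ early and all $j$'s late. Give such a generator degree $k$, and give $L''$ degree $0$. This defines a filtration of Lie algebras whose associated graded is the direct product $L'\times L''$. The induced filtration of $M_n$ is preserved by $\Aut(F_g)$. Sorting by the number $t$ of late letters used in $L''$ gives
\[
\operatorname{gr}M_n=\bigoplus_t\,(M_a\otimes M_t)^{\oplus\binom bt(a)_{b-t}}.
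\]
The summand with $t=s$ occupies the fraction $\binom bs(a)_{b-s}(g)_s/(g+a)_b$, which tends to $2^{-g-s}(g)_s/s!>0$. Now repeat the construction on $M_a$, a fixed large number of times. All but a small fraction of the resulting tensor products have at least $r_0$ factors $M_s$. Filter the other factors by tensor powers of $H$.
\end{proof}

\begin{proposition}\label{prop:approx}
For every finite complex $C$ over $\Aut(F_g)$,
\[
\limsup_{n\to\infty}\frac{\dim H_j(C\otimes_{\Aut(F_g)}M_n)}{\dim M_n}\le b_j^{(2)}(C).
\]
\end{proposition}

\begin{proof}
Given $\delta$, take $S$ as in \eqref{eq:luck}. Since $F_g$ is residually nilpotent, we can choose $s\ge2$ so that no element of $S$ acts trivially on $M_s$. Let $P$ be the $3$-adic closure of the image of $\Aut(F_g)$ in $\GL(M_s)$.

Let $z$ lie in a finite normal subgroup of $P$. It commutes with a positive power of every element of $P$, so it acts on $H$ as $\pm1$. Conjugation by a generator of $F_g$ acts unipotently on $M_s$, with a nonzero leading term that raises the order of vanishing by one. If $z$ acted on $H$ as $-1$, it would reverse the sign of this term. So $z$ acts trivially on $H$. It is then unipotent of finite order, and $z=1$. Thus Lemma~\ref{lem:rank} applies.

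By \eqref{eq:luck} and Lemma~\ref{lem:generic}(1), the limit along generic sequences is at most $b_j^{(2)}(C)+\delta$. Determinants in $P$ are $\pm1$, so those in $P_1$ equal $1$. The representations $H^{\otimes m}$ are small, since $H$ is a subquotient of $M_s$. By Lemma~\ref{lem:generic}(2), the normalized Betti number for $M_s^{\otimes r}\otimes H^{\otimes m}$ is less than $b_j^{(2)}(C)+2\delta$ for large $r$, uniformly in $m$. Betti numbers are subadditive for filtrations, so Lemma~\ref{lem:degenerate} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:mgn}} We have $\dim M_{n-1}=(n+g-2)!/(g-1)!$. So \eqref{eq:conf}, Proposition~\ref{prop:approx}, and \eqref{eq:based} give
\begin{equation}\label{eq:final}
\limsup_{n\to\infty}\frac{\beta_c(g,n)}{(n+g-2)!}\le\frac{b^{(2)}_{[c]}(C(g))}{(g-2)!}.
\end{equation}
Parts (1) and (2) now follow from Theorem~\ref{thm:outer} and the inequalities
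\[
\frac{|E_{2c}|}{(2c)!}<2\Big(\frac2\pi\Big)^{2c+1},\qquad(1-2^{-g})\zeta(g)>1.
\]

Let $g$ be even, so that $a$ is odd. The upper bounds in (3) follow from $\pi/2<1.58$ and $\sinh(\pi/2)<2.31$. The lower bound on the total follows from \eqref{eq:euler}. The sign of $B_g$ is $(-1)^{g/2-1}$, and the terms of \eqref{eq:euler} with this sign are those with $a\equiv1\pmod4$. Therefore
\[
\liminf_{n\to\infty}\frac{\beta_{g/2-1}(g,n)}{N_{g,n}}\ge1-\sum_{a=5,9,\dots}\frac{(\pi/2)^a}{a!}>0.92.
\]
Corollary~\ref{cor:mgn} follows, since $\sum_{a=7,9,\dots}(\pi/2)^a/a!<0.005$ and $0.92/2.31>1/3$. \qed

\section{Remarks on concentration}

Theorem~\ref{thm:singer} gives concentration in a single degree, and Theorem~\ref{thm:main} does not. The difference is caused by tadpoles, whose flows contribute no area. We expect that $C(g)$ is $\ell^2$-acyclic for odd $g$, and has $\ell^2$-homology only in codimension $g/2-1$ for even $g$. By \eqref{eq:final}, this would replace all the numerical constants in Theorem~\ref{thm:main}(3) by $1+o(1)$. We have not proved this, and we obtain no lower bound for odd $g$.

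For $n=0$, Borinsky \cite{Bor} showed that the homology of $\Delta_g$ grows super-exponentially with $g$, by an Euler characteristic computation that does not locate it. Our results suggest that most of it lies near degree $5g/2$. They do not prove this, since we take $n\to\infty$ with $g$ fixed.

\end{document}
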